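\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\pp}{\mathfrak{p}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\red}{red}

\title{Proof complexity of primality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a prime $p$ with $m$ binary digits, the tautology $\tau_p$ states that $p$ is not a product of two smaller numbers. Whether these tautologies have short proofs in the Extended Frege system EF has been open since the work of Kraj\'{\i}\v{c}ek and Pudl\'ak in the 1990s. To our knowledge, all earlier upper bounds are exponential in $m$.

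We show unconditionally that every $\tau_p$ has an EF-proof of size $m^{O((\log\log m)^2)}$. To this end we give a nondeterministic primality test whose soundness is provable in the theory of bounded arithmetic $V^1$ with no additional axioms. The main step is a construction of power residue symbols of odd prime order inside $V^1$. Whether the exponent can be made constant remains open.
\end{abstract}

\section{Introduction}

Primality is one of the basic properties that can be decided without the exhaustive search suggested by their definition. Pratt \cite{Pratt} showed that every prime has a short certificate, and Agrawal, Kayal and Saxena \cite{AKS} found a polynomial time test. That a given $m$-bit prime $p$ has no factorization is expressed by a propositional tautology $\tau_p$ of size polynomial in $m$, with atoms for the bits of the two factors. Trial division proves $\tau_p$ in size $2^{m/2}m^{O(1)}$.

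Kraj\'{\i}\v{c}ek and Pudl\'ak \cite{KP} studied these formulas in connection with feasible interpolation. For their results on factoring and the discrete logarithm they had to add the formulas $\tau_p$ to EF as axioms, or to assume an NP-definition of primes with provable soundness. This left open whether EF itself has short proofs of $\tau_p$. The usual soundness proofs for primality tests count the elements of exponentially large sets or use Fermat's little theorem. A proof of the latter in $V^1$, the theory corresponding to EF, would give a polynomial time algorithm that splits a number given a Fermat witness. The known formalizations accordingly use stronger theories. Je\v{r}\'abek \cite{Jer} proves Fermat's little theorem and quadratic reciprocity from additional pigeonhole and parity principles, and Jalali and Je\v{z}il \cite{JJ} prove the correctness of the test of \cite{AKS} in the counting theory $T_2^{\mathrm{count}}$. We know of no earlier bound $2^{o(m)}$ on the size of EF-proofs of $\tau_p$.

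We prove that every $\tau_p$ has an EF-proof of size $m^{O((\log\log m)^2)}$. This settles the quasi-polynomial form of the problem, and it excludes even a lower bound $m^{(\log m)^{\varepsilon}}$. We do not reach a polynomial bound. As a consequence, the two results of \cite{KP} mentioned above hold for EF without extra axioms, with the same almost polynomial overhead.

The method comes from Gaysin's work on constraint satisfaction \cite{Gaysin}, which builds on Cook's translation \cite{Cook}. To get short proofs for the negative instances of a problem, it is enough for the theory to prove that the steps of an algorithm do not lose all solutions. The transcript of the run may carry any auxiliary data, and the theory need not know why these data exist. For us the solutions are the divisors of a number, and the steps restrict their residues modulo small primes. Hilbert's reciprocity law and the distribution of primes are used only outside the theory, to show that a short transcript exists.

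The other ingredients have the following origins. The restrictions on residues, and the idea of using primes $q$ for which $q-1$ shares many factors with a fixed number, are from the test of Adleman, Pomerance and Rumely \cite{APR}. We recover a divisor from lists of residues by the polynomial method of H\aa stad \cite{Has} and of Guruswami, Sahai and Sudan \cite{GSS}; this lets us keep the orders of all characters very small. Our construction of the residue symbol is suggested by Kubota's theorem \cite{Kub} and by reduction theory based on minimal vectors \cite{Ash}. The descent proving its multiplicativity is modelled on Tate's version of Gauss's first proof of quadratic reciprocity \cite[\S 11]{Mil}, \cite{BT}.

Section \ref{s:pre} collects the background from number theory and bounded arithmetic. Section \ref{s:res} introduces certificates for a single restriction on the divisors, and Section \ref{s:test} assembles them into a primality test. Section \ref{s:sound} proves the soundness of the test in $V^1$. The main theorem is stated and proved in Subsection \ref{s:main}.

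\section{Preliminaries}\label{s:pre}

\subsection{Basic notions from number theory}

We write $\Z_k$ for $\Z/k\Z$. Throughout, $\ell$ is an odd prime, $\zeta$ is a root of $\Phi_\ell=1+X+\dots+X^{\ell-1}$, and
\[
K=\Q(\zeta),\qquad \OO=\Z[\zeta],\qquad \lambda=1-\zeta .
\]

\begin{definition}[Symbol]
A map $c:K^*\times K^*\to\Z_\ell$ is a \emph{pairing} if it is a homomorphism in each argument and $c(x,x)=0$ for all $x$. Put
\[
\partial c(x,y,z)=c(x,y)+c(y,z)+c(z,x).
\]
A pairing is a \emph{symbol} if $\partial c(x,y,z)=0$ whenever $x+y+z=0$.
\end{definition}

Any pairing satisfies $c(x,y)=-c(y,x)$ and $\partial c(wx,wy,wz)=\partial c(x,y,z)$. Since $\ell$ is odd, it also satisfies $c(-1,x)=0$.

For a prime ideal $\pp\neq(\lambda)$ of $\OO$ with norm $N\pp$ and valuation $v_\pp$, define $\ind_\pp:(\OO/\pp)^*\to\Z_\ell$ and the \emph{tame symbol} $c_\pp$ by
\[
x^{(N\pp-1)/\ell}\equiv\zeta^{\ind_\pp(x)}\pmod{\pp},\qquad
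c_\pp(x,y)=\ind_\pp\bigl(y^{v_\pp(x)}/x^{v_\pp(y)}\bigr).
\]
The three results below are used only outside bounded arithmetic.

\begin{theorem}[{Hilbert reciprocity \cite[V.3, VI.8]{Neu}}]\label{t:hilb}
There is a symbol $c_\lambda$, depending only on the classes of its arguments modulo $\ell$-th powers of the $\lambda$-adic completion of $K$, such that
$c_\lambda(x,y)+\sum_{\pp\neq(\lambda)}c_\pp(x,y)=0$ for all $x,y\in K^*$.
\end{theorem}

By the binomial series, a $\lambda$-adic integer congruent to $1$ modulo $\ell^2$ is an $\ell$-th power.

Call a homomorphism $\psi:\Z_f^*\to\Z_\ell$ \emph{admissible} if $f>1$ is a product of distinct primes $q\equiv1\pmod\ell$ and $\psi$ is nonzero on each factor $\Z_q^*$.

\begin{lemma}[Gauss sums, cf.\ \cite{APR}]\label{l:gauss}
If $\psi$ is admissible, there is a divisor $\alpha$ of $f^\ell$ in $\OO$ such that $\ind_\pp(\alpha)=-\psi(N\pp)$ for all $\pp\nmid\ell f$.
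\end{lemma}

\begin{proof}
Let $g=\sum_{x\in\Z_f^*}\zeta^{\psi(x)}e^{2\pi ix/f}$ and $\alpha=g^\ell$. The character $\zeta^\psi$ is primitive, so $g\bar g=f$. Automorphisms over $K$ multiply $g$ by powers of $\zeta$, so $\alpha\in\OO$. Since $N\pp\equiv1\pmod\ell$, raising the sum to the power $N\pp$ gives $g^{N\pp}\equiv\zeta^{-\psi(N\pp)}g$ modulo $\pp$. Now cancel $g$.
\end{proof}

Let $\pi(y)$ count the primes up to $y$, and let $\pi(y;t,a)$ count those congruent to $a$ modulo $t$. The next theorem is the case $B=1/3$, $x=T^6$ of the estimate for primes in progressions in \cite[Introduction and Section 2]{AGP}.

\begin{theorem}[\cite{AGP}]\label{t:agp}
There is a constant $D$ such that for every sufficiently large $T$ there is a set of at most $D$ exceptional integers greater than $1$ with the following property. If $t\le T$ has no exceptional divisor, $\gcd(a,t)=1$ and $T^5\le y\le T^6$, then $\pi(y;t,a)\ge\pi(y)/(2\varphi(t))$.
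\end{theorem}

\subsection{The theory $V^1$ and the primality tautologies}

We refer to \cite{CN,Kra} for the two-sorted theory $V^1$, which is equivalent to Buss's theory $S^1_2$. Objects of the number sort play the role of unary numbers. Binary integers, rationals, polynomials and lists are coded by strings. The theory defines all polynomial time functions, and it proves induction and minimization on the number sort for $\Sigma^{1,b}_1$-formulas containing them. It proves the usual laws of sums and products of lists, division with remainder and B\'ezout's identity for binary integers. It also proves the pigeonhole principle for explicitly listed sets, which is the only form of that principle used inside the theory below.

\begin{theorem}[\cite{Cook,CN,Kra}]\label{t:cook}
If $V^1$ proves the universal closure of a $\Sigma^{1,b}_0$-formula, then the propositional translations of this formula have EF-proofs of size polynomial in the lengths of the strings.
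\end{theorem}

\begin{definition}[Primality tautology]
For an $m$-bit prime $p$, the formula $\tau_p$ has atoms for the bits of two $m$-bit numbers $x,y$ and for the gates of the school multiplication circuit. It says that if all gates are computed correctly and the output is $p$, then $x=1$ or $y=1$.
\end{definition}

Any other multiplication circuits whose correctness is provable in $V^1$ would serve equally well.

\subsection{Auxiliary functions and relations in $V^1$}

In this subsection we argue in $V^1$, with $\ell$ of the number sort. An element of $K=\Q[X]/(\Phi_\ell)$ is the list of its \emph{coordinates} in the basis $1,\zeta,\dots,\zeta^{\ell-2}$.

Expanding $\Phi_\ell(1-\lambda)=0$ gives $\lambda^{\ell-1}=-\ell(1+\lambda y)$ with $y\in\OO$. So $\ell$ divides $\lambda^{\ell-1}$, and repeated substitution of $\ell=-\lambda^{\ell-1}-\lambda y\ell$ shows that $\lambda^{\ell-1}$ divides $\ell$. Hence every nonzero $x\in\OO$ is uniquely of the form $\lambda^kx'$ with $x'\in\OO\setminus\lambda\OO$. As $\OO/\lambda\OO=\Z_\ell$, the ring $\OO$ is a domain. An element fixed by all automorphisms $\zeta\mapsto\zeta^j$ is rational. Thus $K$ is a field, with inverses computed from products of conjugates.

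Define the \emph{size} of $x\in K$ by
\[
\|x\|=\min\Bigl\{\sum_{i<\ell}|x_i| : x=\sum_{i<\ell}x_i\zeta^i,\ x_i\in\Q\Bigr\}.
\]
Two representations differ by a constant added to all $x_i$, and the minimum is attained when the median of the $x_i$ is zero. So the size is computable in polynomial time and is a positive integer on $\OO\setminus\{0\}$. It is subadditive, submultiplicative and invariant under automorphisms, and it extends the absolute value on $\Q$. If $\mu$ is the largest absolute value of a coordinate of $x$, then $\mu\le\|x\|\le(\ell-1)\mu$.

When $X^\ell$ exists in the number sort and $X\ge2$, we put
\[
E(X)=\{e\in\OO:0<\|e\|\le X\},\qquad P_X=\prod_{e\in E(X)}e,\qquad R_X=\OO[1/P_X].
\]
The set $E(X)$ is a list of at most $(2X+1)^{\ell}$ elements, all of which are units of $R_X$. It is closed under automorphisms, so $P_X$ is a nonzero rational integer. An element whose least common denominator has $j$ bits lies in $R_X$ if and only if this denominator divides $P_X^j$. Hence membership in $R_X$ and in $R_X^*$ is decidable in polynomial time.

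\begin{lemma}[Dirichlet, Hurwitz]\label{l:dir}
$V^1$ proves the following. Let $k\in\{1,2\}$, let $\xi_1,\dots,\xi_k\in K$, and let $M\ge1$ be such that $(\ell M)^{2\ell}$ exists in the number sort. Then there are $e\in E(\ell(\ell M)^k)$ and $\kappa_i\in\OO$ with $\|e\xi_i-\kappa_i\|\le1/M$ for all $i\le k$.
\end{lemma}

\begin{proof}
Cut $[0,1)$ into $\ell M$ equal intervals. There are more than $(\ell M)^{k(\ell-1)}$ elements $x\in\OO$ with coordinates in $[0,(\ell M)^k]$. For two of them, the fractional parts of corresponding coordinates of the $x\xi_i$ all fall into the same intervals. Let $e$ be their difference.
\end{proof}

\section{Residue certificates}\label{s:res}

A residue certificate will guarantee that a function $\psi$ on $\Z_f^*$ vanishes on all positive divisors of $n$. Its main part describes a symbol by finite tables.

\subsection{Tables and certificates}

\begin{definition}[Tame table]
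A \emph{tame table} consists of a prime $r\ne\ell$, monic $g,h\in\Z[X]$ with $gh\equiv\Phi_\ell\pmod r$, the multiplication table of $F=\Z_r[X]/(g)$, and the table of a homomorphism $\theta:F^*\to\Z_\ell$. We require that $F$ be a field in which $h\neq0$.

Let $\red:\OO\to F$ be the reduction map and let $\varpi=h(\zeta)/r$. For nonzero $x\in\OO$ let $v(x)\ge0$ be the exponent for which $x'=\varpi^{v(x)}x$ lies in $\OO$ and $\red x'\ne0$. The pairing of the table is
\[
(x,y)\mapsto v(x)\,\theta(\red y')-v(y)\,\theta(\red x').
\]
\end{definition}

\begin{definition}[Wild table]
The \emph{class} of $\lambda^kx'$, where $x'\in\OO\setminus\lambda\OO$, is $(k\bmod\ell,\ x'\bmod\ell^2)$. A \emph{wild table} is a $\Z_\ell$-valued function $c_0$ on pairs of classes which is a homomorphism in each argument and vanishes on the diagonal. We require $\partial c_0(x,y,-x-y)=0$ for all nonzero $x,y\in\OO$ with coordinates in $[0,\ell^4)$.
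\end{definition}

Both pairings extend from $\OO\setminus\{0\}$ to $K^*$ by writing elements as fractions. Lemma \ref{l:symbol} below shows that they are well defined and computable in polynomial time.

\begin{definition}[Residue certificate]
Let $n$ be a positive binary integer and let $\psi:\Z_f^*\to\Z_\ell$ be given by a table. A \emph{residue certificate} for $(n,\psi)$ consists of a number $A\ge8\ell^3$, a padding string of length $fA^{100\ell}$, a wild table $c_0$, a list of tame tables, and elements $\alpha_0,\xi_0\in\OO$. Put
\[
B=A^{10},\qquad R=R_A,\qquad R'=R_B\supseteq R,
\]
and let $c$ be the sum of the pairings of all the tables. We require:
\begin{enumerate}
\item[(C1)] $c(x,y)=0$ whenever $x,y$ are units of $R'$ and each of them is a quotient of two elements of $E(B^2)$.
\item[(C2)] $\alpha_0$ is a unit of $R$, and $\alpha_0\equiv\xi_0^\ell\pmod{n\OO}$.
\item[(C3)] $n$ is coprime to $\ell f$ and to the prime $r$ of each tame table. Each tame table with $v(\alpha_0)\ne0$ has $r\mid f$.
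\item[(C4)] For all integers $0<a<\ell^2f$ coprime to $\ell f$,
\[
\psi(a)=c_0(\alpha_0,a)+\sum v(\alpha_0)\,\theta(\red a),
\]
where the sum is over the tame tables with $v(\alpha_0)\ne0$.
\end{enumerate}
\end{definition}

Because of the padding, all these requirements can be checked exhaustively in polynomial time.

\subsection{Existence of residue certificates}

\begin{lemma}\label{l:exist}
There is a constant $C_0$ such that the following holds. If $\psi:\Z_f^*\to\Z_\ell$ is admissible, $n>(f\ell^\ell)^{C_0}$ is an $m$-bit prime and $\psi(n)=0$, then $(n,\psi)$ has a residue certificate of length $(mf\ell^\ell)^{O(1)}$.
\end{lemma}

\begin{proof}
Let $A=\max(8\ell^3,\ \ell\lceil f^{1/(\ell-1)}\rceil)$, so that $A^\ell=(f\ell^\ell)^{O(1)}$. Let $S$ be the set of prime ideals $\pp\ne(\lambda)$ dividing $P_B$. Each of them divides an element of $E(B)$ and so has norm at most $B^{\ell}$. For $\pp=(r,g(\zeta))\in S$ take the tame table with $\theta=\ind_\pp$. Since $\Phi_\ell$ is separable modulo $r$, we have $h(\zeta)\notin\pp$ and $v_\pp(\varpi)=-1$. So the pairing of this table is $c_\pp$. For $c_0$ take $c_\lambda$, which depends only on classes. By Theorem \ref{t:hilb},
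\begin{equation}\label{e:out}
c(x,y)=-\sum_{\pp\notin S,\ \pp\ne(\lambda)}c_\pp(x,y).
\end{equation}
The right side vanishes on units of $R'$, which gives (C1).

Take $\alpha_0$ from Lemma \ref{l:gauss}. A prime ideal dividing $f$ has degree one, hence norm at most $f$. It therefore contains the difference of two distinct elements with coordinates in $[0,\lceil f^{1/(\ell-1)}\rceil]$, and this difference lies in $E(A)$. Thus $\alpha_0\in R^*$. Condition (C3) holds if $C_0$ is large enough. For each $\pp\mid n$ the norm $N\pp$ is a power of $n$, so $\ind_\pp(\alpha_0)=0$ and $\alpha_0$ is an $\ell$-th power modulo $\pp$. As $n$ is unramified, the Chinese remainder theorem gives $\xi_0$, and (C2) holds.

Both sides of (C4) depend only on $a$ modulo $\ell^2f$. So we may replace $a$ by a congruent positive integer lying in no ideal from $S$. The right side is then $c(\alpha_0,a)$, and by \eqref{e:out}
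\[
c(\alpha_0,a)=\sum_{\pp\mid a}v_\pp(a)\ind_\pp(\alpha_0)=-\psi(a^{\ell-1})=\psi(a).
\]
The bound on the length follows from the bounds on $A^\ell$ and on the norms.
\end{proof}

\section{The primality test}\label{s:test}

\subsection{Outline of the test}

The test uses residue certificates to confine the residues of a divisor $d$ modulo many primes $q$ to short lists. These lists depend on a single unknown index $i<t$. For each $i$ the test then exhibits a polynomial that must vanish at $d$, and it inspects the possible integer roots.

\begin{definition}[Primality certificate]
Let $n>1$ have $m$ bits. A \emph{trivial} primality certificate for $n$ is a record of unsuccessful trial division. A \emph{nontrivial} one consists of the following data.
\begin{enumerate}
\item[(P1)] A product $t$ of distinct odd primes and a set $Q$ of primes, all written in unary, such that $s=\prod_{q\in Q}q$ is coprime to $n$. For a prime $\ell\mid t$ put $Q_\ell=\{q\in Q:\ell\mid q-1\}$.
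\item[(P2)] For each prime $\ell\mid t$ with $Q_\ell\neq\emptyset$, an element $q_\ell\in Q_\ell$. For each $q\in Q_\ell$, a function $\chi_{\ell,q}:\Z_q^*\to\Z_\ell$ and an element $b_{\ell,q}\in\Z_\ell$, where $b_{\ell,q_\ell}=1$. For each $q\in Q_\ell\setminus\{q_\ell\}$, a residue certificate for $n$ and
\[
\psi_{\ell,q}=\chi_{\ell,q}-b_{\ell,q}\,\chi_{\ell,q_\ell}.
\]
Its modulus $f$ is $q$ if $b_{\ell,q}=0$, and $qq_\ell$ otherwise.
\item[(P3)] For each $i<t$, a nonzero $F_i=\sum_jf_{ij}X^j\in\Z[X]$ with $\sum_j|f_{ij}|n^j<s$. For every $q\in Q$ it must vanish modulo $q$ on the list
\[
L_{i,q}=\{a\in\Z_q^*:\chi_{\ell,q}(a)=i\,b_{\ell,q}\text{ for all primes }\ell\mid\gcd(t,q-1)\}.
\]
\item[(P4)] A polynomial $G\in\Z[X]$ such that each $F_i$ divides $G^{\deg F_i}$ in $\Q[X]$. A prime $r$, in unary, modulo which $G$ and its derivative $G'$ have no common root. For each root $a$ of $G$ modulo $r$, an integer $0\le\hat a<r^m$ with $\hat a\equiv a\pmod r$ and $G(\hat a)\equiv0\pmod{r^m}$. No $\hat a$ with $1<\hat a<n$ may divide $n$.
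\end{enumerate}
We write $\mathrm{Cert}(n,W)$ for the polynomial time relation saying that $W$ is a primality certificate for $n$.
\end{definition}

\subsection{Completeness of the test}

\begin{theorem}\label{t:complete}
Every $m$-bit prime has a primality certificate of length $m^{O((\log\log m)^2)}$.
\end{theorem}

\begin{proof}
Trivial certificates cover any finite set of primes, so let the prime $n$ be large. Put $w=2\lceil\log_2m\rceil$, let $T$ be the product of the first $w+D$ odd primes, and put $L=T^5$. Both $\ln T$ and the largest prime factor of $T$ are $O(w\log w)$. By deleting $D$ prime factors of $T$, among them one from each exceptional divisor in the sense of Theorem \ref{t:agp}, we get a number $t$ with $w$ prime factors and no exceptional divisor. Let
\[
Q=\{q\text{ prime}: q\nmid t,\ q\le L\gcd(t,q-1)\}.
\]
By the Chinese remainder theorem,
\[
\sum_{a\in\Z_t^*}\gcd(t,a-1)=\prod_{\ell\mid t}\bigl(\ell+(\ell-2)\bigr)=2^w\varphi(t).
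\]
Theorem \ref{t:agp} and the bound $\pi(y)\ge y/\ln y$ now give
\[
|Q|\ge\sum_{a\in\Z_t^*}\frac{L\gcd(t,a-1)}{2\varphi(t)\cdot6\ln T}=\frac{2^wL}{12\ln T}>4Lm .
\]
Hence $s>n^{4L}$. Every $q\in Q$ satisfies $q\le T^6<n$, so (P1) holds.

Let each $\chi_{\ell,q}$ be a surjective homomorphism. If possible, choose $q_\ell$ with $\chi_{\ell,q_\ell}(n)\ne0$ and put $b_{\ell,q}=\chi_{\ell,q}(n)/\chi_{\ell,q_\ell}(n)$. Otherwise choose $q_\ell$ arbitrarily and put $b_{\ell,q}=0$ for $q\ne q_\ell$. In both cases $\psi_{\ell,q}$ is admissible and vanishes at $n$. Moreover
\[
f\ell^\ell\le T^{12}\ell^\ell=\exp\bigl(O(w\log^2w)\bigr)=m^{O((\log\log m)^2)}.
\]
So Lemma \ref{l:exist} provides the certificates in (P2).

Each list $L_{i,q}$ has $(q-1)/\gcd(t,q-1)<L$ elements. Thus, for fixed $i$, the values of a polynomial modulo $q$ on $L_{i,q}$, for all $q\in Q$, form one of at most $s^L$ patterns. There are more than $s^L$ polynomials of degree less than $2L$ with integer coefficients in $[0,\sqrt s]$. Let $F_i$ be the difference of two with the same pattern. Then $\sum_j|f_{ij}|n^j\le\sqrt s\,n^{2L}<s$, which gives (P3).

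Let $G$ be the product of the distinct primitive irreducible factors of $\prod_iF_i$. By the standard bounds on factors and determinants, $G$ and the nonzero resultant of $G$ and $G'$ have bit length $T^{O(1)}$. So some prime $r\le T^{O(1)}$ does not divide the resultant. Hensel's lemma gives the numbers $\hat a$, and none is a proper divisor of the prime $n$. This gives (P4). Apart from the at most $wT^6$ residue certificates, all the data have length $(mT)^{O(1)}$.
\end{proof}

\section{Soundness of the test in a theory of bounded arithmetic}\label{s:sound}

The main task is to derive $c(\alpha_0,d)=0$ from the fact that $\alpha_0$ is an $\ell$-th power modulo $d$. Classically one uses the power residue symbol of $\alpha_0$ modulo $d$, whose definition rests on Fermat's little theorem. We define a substitute $J$ by Euclid's algorithm and prove its properties from the finite checks in the certificate.

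In Subsections \ref{s:local}--\ref{s:mult} we argue in $V^1$ about an arbitrary residue certificate. The padding ensures that Lemma \ref{l:dir} is available for all values of $M$ that occur, and that its witnesses can be found by a polynomial time search.

\subsection{Local symbols and division with remainder}\label{s:local}

\begin{lemma}\label{l:symbol}
$V^1$ proves that $c$ is a symbol, given by a polynomial time function.
\end{lemma}

\begin{proof}
It suffices to treat each table separately. Consider a tame table. If $\red x=0$, then $x\in g(\zeta)\OO+r\OO$, so $\varpi x\in\OO$. If $\red x\ne0$, then $\red(h(\zeta)^jx)\ne0$, so $\varpi^jx\notin\OO$ for all $j\ge1$. Hence $v(x)$ is unique, and it is found by multiplying by $\varpi$ until the reduction is nonzero. To see that this stops, write the product of all conjugates of $x$ as $r^jN$ with $N\in\Z$ prime to $r$. Then $\varpi^{j+1}x\in\OO$ would imply $h(\zeta)^{j+1}N\in r\OO$, which is false. By uniqueness $v(xy)=v(x)+v(y)$ and $(xy)'=x'y'$, so the table defines a pairing.

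Let $x+y+z=0$. Scaling does not change $\partial$, so we may assume that $x,y,z\in\OO$ and that not all of them reduce to zero. Then at least two, say $x$ and $z$, have nonzero reduction. If $v(y)=0$, all three terms vanish. Otherwise $\red z=-\red x$, and their sum is $v(y)(\theta(\red z)-\theta(\red x))=v(y)\theta(-1)=0$.

The wild table defines a pairing by definition. Here we may likewise assume that $x,y,z\in\OO$ and $\lambda\nmid xz$. If $\ell^2\mid y$, then $z$ and $-x$ have the same class, and $\partial c_0(x,y,z)=c_0(x,y)+c_0(y,x)=0$. Otherwise $y=\lambda^ky'$ with $\lambda\nmid y'$ and $\lambda^k\mid\ell^2$. The classes of $x,y,z$ are then determined by $x,y$ modulo $\ell^4$, and the identity is one of those required of the table.
\end{proof}

Let $\alpha,\beta\in K$, $\beta\ne0$ and $M\le8\ell$. Lemma \ref{l:dir} for $\alpha/\beta$ gives
\begin{equation}\label{e:div}
e\alpha=\kappa\beta+\eta\beta,\qquad e\in E(\ell^2M)\subseteq R^*,\quad\kappa\in\OO,\quad\|\eta\|\le1/M .
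\end{equation}
We call $\eta\beta$ the \emph{$M$-remainder} of $\alpha$ modulo $\beta$. It lies in $\OO$ if $\alpha$ and $\beta$ do. With $2$-remainders, each step of Euclid's algorithm at least halves the size, so the algorithm runs in polynomial time. Thus any two elements of $R$ have a greatest common divisor which is an $R$-linear combination of them, and coprimality in $R$ is decidable in polynomial time. For $\alpha,\beta\in\OO$ with $\beta\ne0$, the divisor found lies in $\OO$ and has size at most $\|\beta\|$.

\subsection{Short vectors and units}

Let $X\in\{A,B\}$ and $k\in\{1,2\}$. List the elements of $E(X)$ periodically as $e_1,e_2,\dots$, and put $\Pi_i=e_1\cdots e_i$.

\begin{definition}[Gauge]
For a basis $\mathbf b=(b_j)_{j\le k}$ of $R_X^k$ and an exponent $i\ge0$ of the number sort, the \emph{elementary gauge} $\GG(\mathbf b,i)$ is the pair $(\Lambda,\nu)$ given by
\[
\Lambda=\Pi_i^{-1}\sum_j\OO b_j,\qquad \nu\Bigl(\sum_j\xi_jb_j\Bigr)=2^{-i}\max_j\|\xi_j\|\quad(\xi_j\in K).
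\]
Put $(\Lambda,\nu)\vee(\Lambda',\nu')=(\Lambda\cap\Lambda',\max(\nu,\nu'))$, and write $(\Lambda,\nu)\le(\Lambda',\nu')$ if $\Lambda\supseteq\Lambda'$ and $\nu\le\nu'$. A \emph{gauge} is a join of at most three elementary gauges. A nonzero $v\in\Lambda$ is \emph{$C$-short} for the gauge $(\Lambda,\nu)$ if $\nu(v)\le C\nu(x)$ for all nonzero $x\in\Lambda$.
\end{definition}

In any gauge, $\Lambda$ is an $\OO$-submodule of $R_X^k$, and each $x\in R_X^k$ has a multiple $P_X^jx$ in $\Lambda$. The function $\nu$ is subadditive and positive on nonzero vectors, and $\nu(\xi x)\le\|\xi\|\nu(x)$ for $\xi\in K$. Both $\Lambda$ and $\nu$ are computable in polynomial time.

\begin{lemma}\label{l:gauge}
$V^1$ proves the following.
\begin{enumerate}
\item[(1)] $\GG(\mathbf b,i+1)\le\GG(\mathbf b,i)$. For each list of bases there is $I\geq1$ such that $\GG(\mathbf b,i+I)\le\GG(\mathbf b',i)$ for all $i$ and all $\mathbf b,\mathbf b'$ in the list.
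\item[(2)] For each list of gauges there is a list of $2$-short vectors, one for each gauge.
\item[(3)] If $\GG'$ arises from $\GG$ by lowering one exponent by one, then a $C$-short vector for $\GG'$ is $2XC$-short for $\GG$.
\item[(4)] Let $j\in\{1,2\}$ and $C\le B$. If $v_1,\dots,v_j$ are $C$-short and $x\in\Lambda$ is in their $K$-span, then $ex\in\sum_i\OO v_i$ for some $e\in E(\ell(3\ell C)^j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first claim is immediate. For the second, take a multiple $I$ of $|E(X)|$ such that $\Pi_I$, a power of $P_X$, clears the denominators of all transition matrices, and $2^I$ is at least twice the size of each of their entries. Then use $\Pi_{i+I}=\Pi_i\Pi_I$.

(2) Fix an integer $N>0$ such that $N\nu$ is integer-valued on $\Lambda$ for each gauge in the list, and fix one nonzero vector in each $\Lambda$. Consider the lists of nonzero vectors, one from each $\Lambda$, whose values of $\nu$ do not exceed those of the fixed vectors. Their codes have polynomially bounded length. By $\Sigma^{1,b}_1$-minimization, choose such a list with the least sum of the binary lengths of the integers $N\nu(v)$. An entry that is not $2$-short could be replaced so as to lower this sum.

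(3) Let the exponent drop from $i$ to $i-1$, and let $v$ be $C$-short for $\GG'=(\Lambda',\nu')$. Then $v\in\Lambda$. For nonzero $x\in\Lambda$ we have $e_ix\in\Lambda'$, so $\nu(v)\le\nu'(v)\le C\nu'(e_ix)\le2XC\nu(x)$.

(4) Write $x=\sum_i\xi_iv_i$ and apply Lemma \ref{l:dir} with $M=3C$. The vector $y=ex-\sum_i\kappa_iv_i$ lies in $\Lambda$. If it were nonzero, we would get $\nu(y)\le\sum_i\nu(v_i)/(3C)\le\frac23\nu(y)$.
\end{proof}

To pass from one basis to another we let a pair of exponents $(a,b)$ run through the sequence
\begin{equation}\label{e:seq}
(0,I),\ (0,I-1),\ \dots,\ (0,0),\ (1,0),\ \dots,\ (I,0).
\end{equation}

\begin{lemma}\label{l:units}
$V^1$ proves that $c(u,u')=0$ for all units $u,u'$ of $R'$.
\end{lemma}

\begin{proof}
By (C1), it suffices to write each unit $u$ as a product of units that are quotients of elements of $E(B^2)$. Let $X=B$ and $k=1$, and take $I$ from Lemma \ref{l:gauge}(1) for the bases $(1)$ and $(u)$. As $(a,b)$ runs through \eqref{e:seq}, the gauge $\GG((1),a)\vee\GG((u),b)$ goes from $\GG((1),0)$ to $\GG((u),0)$. Choose a $2$-short vector for each of these gauges, the first being $1$ and the last $u$. Lemma \ref{l:gauge}(4), with $x$ a power of $P_B$, shows that all of them are units of $R'$.

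Let $w,w'$ be two neighbours in this list, where $w$ belongs to the gauge $(\Lambda,\nu)$ with the larger exponent. By Lemma \ref{l:gauge}(3), $w'$ is $4B$-short for this gauge. By Lemma \ref{l:gauge}(4), $ew'/w\in\OO$ for some $e\in E(6\ell^2)$. Put $N=64\ell^2B$. Lemma \ref{l:dir} gives
\[
\frac{e'w'}{Nw}=\kappa+\eta,\qquad e'\in E(8\ell^2),\quad\kappa\in\OO,\quad\|\eta\|\le\tfrac18 .
\]
If the vector $\kappa w=e'w'/N-\eta w$ of $\Lambda$ were nonzero, we would get
\[
\nu(\kappa w)\le\Bigl(\frac{8\ell^2\cdot4B}{N}+\frac28\Bigr)\nu(\kappa w)=\tfrac34\,\nu(\kappa w).
\]
So $\kappa=0$, and $ee'w'/w=eN\eta$ is an element of $\OO$ of size at most $48\ell^4B\le B^2$. Also $ee'\in E(B^2)$. Hence $w'/w$ and its inverse are quotients of the required kind, and $u$ is the product of the ratios of neighbours.
\end{proof}

\subsection{Construction of the residue symbol}

From now on we put $c(0,x)=c(x,0)=0$. For $v,w\in K^2$ let $[v,w]$ be the determinant with rows $v,w$. A vector is \emph{unimodular} over a ring if its coordinates lie in the ring and generate the unit ideal. Two vectors are \emph{adjacent} if both are unimodular over $R'$ and $[v,w]$ is zero or a unit of $R'$. If the determinant of adjacent vectors is zero, they differ by a unit factor.

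Fix coprime $\alpha,\beta\in R$. Let $z=(\beta,-\alpha)$ and $\phi(v)=[z,v]$, so that $\phi(x,y)=x\alpha+y\beta$. For adjacent $v,w$ define
\[
\omega_\phi(v,w)=c(\phi v,\phi w)+c([v,w],\phi v)-c([v,w],\phi w).
\]
We omit the index when $\phi$ is clear. Note that $\omega(w,v)=-\omega(v,w)$ and $\omega(v,v)=0$.

\begin{lemma}\label{l:tri}
$V^1$ proves that $\omega(u,v)+\omega(v,w)+\omega(w,u)=0$ for pairwise adjacent vectors $u,v,w$.
\end{lemma}

\begin{proof}
We use Lemma \ref{l:units} in each case. The sum is alternating in $u,v,w$, so their order does not matter.

If $\phi u=0$, then $u$ is a unit multiple of $z$. Hence each of $\phi v$ and $\phi w$ is zero or a unit, and all terms vanish. So assume that $\phi u,\phi v,\phi w$ are nonzero.

Suppose that all three determinants are nonzero. The elements $[v,w]\phi u$, $[w,u]\phi v$, $[u,v]\phi w$ have sum zero, so $\partial c$ vanishes on them. Expand this value of $\partial c$. The terms pairing two determinants vanish, and what remains is the cyclic sum of
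\[
c(\phi u,\phi v)+c([v,w],\phi v)-c([w,u],\phi u).
\]
After regrouping, this is the sum in the lemma.

Suppose that $v=\varepsilon u$ for a unit $\varepsilon$. Then $\omega(u,v)=c(\phi u,\varepsilon)$. If $[u,w]\ne0$, expansion gives $\omega(v,w)-\omega(u,w)=c(\varepsilon,\phi u)$, and the claim follows. If $w=\varepsilon'u$, the sum is $\partial c(\phi u,\varepsilon\phi u,\varepsilon'\phi u)=\partial c(1,\varepsilon,\varepsilon')=0$.
\end{proof}

A \emph{path} is a list of vectors unimodular over $R$ in which any two neighbours form a basis of $R^2$. Its \emph{weight} is the sum of $\omega$ over its steps. The next lemma is the central one. It fills a closed path with polynomially many triangles.

\begin{lemma}\label{l:closed}
$V^1$ proves that every closed path has weight zero.
\end{lemma}

\begin{proof}
Let $X=A$, $k=2$ and $C=16A^3$. We first show that any two $C$-short vectors $v,w$ of one gauge are adjacent. The multipliers in Lemma \ref{l:gauge}(4) have size at most $9\ell^3C^2\le288A^7\le B$, so they are units of $R'$. Let $\delta$ be a greatest common divisor in $R$ of the coordinates of $v$. The lemma applied to $v$ and $x=P_A^jv/\delta$, for large $j$, shows that $\delta$ is a unit of $R'$. So $v$, and likewise $w$, is unimodular over $R'$. If $[v,w]\ne0$, apply the lemma to $v,w$ with $x=(P_A^j,0)$ and with $x=(0,P_A^j)$. It shows that $v,w$ generate $R'^2$, so $[v,w]$ is a unit.

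Now let $v_0,\dots,v_N=v_0$ be a closed path with $N>0$, and read indices modulo $N$. Take $I$ from Lemma \ref{l:gauge}(1) for the bases $\mathbf b_j=(v_j,v_{j+1})$. We form a cylindrical grid with rows $i=0,\dots,2I$. Its columns come in $N$ consecutive blocks $j=0,\dots,N-1$, and the columns of each block are indexed by the pairs $(a,b)$ of \eqref{e:seq}. In row $i$ and column $(j,a,b)$ we place the gauge
\[
\GG(\mathbf b_j,a+i)\vee\GG(\mathbf b_{j+1},b+i)\vee\GG(\mathbf b_0,I).
\]
Lemma \ref{l:gauge}(1) gives three facts.
\begin{itemize}
\item The last column of block $j$ and the first column of block $j+1$ carry the same gauges, namely $\GG(\mathbf b_{j+1},i)\vee\GG(\mathbf b_0,I)$.
\item All gauges in row $2I$ equal $\GG(\mathbf b_0,I)$.
\item In row $0$ of block $j$, the vector $v_{j+1}$ is $1$-short. Indeed, the third term of the join can be dropped, and $v_{j+1}$ belongs to both remaining bases. So it lies in $\Lambda$ and has $\nu\le1$. Since $a=0$ or $b=0$, every nonzero vector of $\Lambda$ has $\nu\ge1$.
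\end{itemize}
By Lemma \ref{l:gauge}(2), choose a $2$-short vector at every point of the grid. We may take one and the same vector throughout row $2I$, and $v_{j+1}$ throughout row $0$ of block $j$.

In each cell of the grid, all four gauges arise from one of them by at most three lowerings of an exponent. By Lemma \ref{l:gauge}(3), all four vectors are $2(2A)^3$-short for that gauge, hence pairwise adjacent. By Lemma \ref{l:tri}, the sum of $\omega$ around the cell is zero. Summing over all cells, we find that the sums of $\omega$ around row $0$ and around row $2I$ are equal. The first is the weight of the given path, and the second is zero.
\end{proof}

Let $(v,w)$ be a basis of $R^2$. Run Euclid's algorithm on $(\phi v,\phi w)$, and mirror each step \eqref{e:div} on vectors by passing from $(v,w)$ to $(w,ev-\kappa w)$. This computes a path joining $w$ to the kernel of $\phi$. Let $H_\phi(w)$ be its weight when it is traversed from the kernel to $w$.

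Any other path from the kernel to $w$ has the same weight. Indeed, the starting points $z_1,z_2$ of two such paths are unit multiples of $z$. If $y\in R^2$ satisfies $\phi y=1$, then $z_1,y,z_2$ is a path of weight zero, and Lemma \ref{l:closed} applies.

\begin{definition}[Residue symbol]
For coprime $\alpha,\beta\in R$ put $J(\alpha,\beta)=H_\phi((0,1))$, where $\phi(x,y)=x\alpha+y\beta$.
\end{definition}

The function $J$ is computable in polynomial time from $\alpha$, $\beta$ and the certificate, so it may occur in induction formulas.

\begin{lemma}\label{l:J}
$V^1$ proves that for coprime $\alpha,\beta\in R$, $u\in R^*$ and $\kappa\in R$:
\begin{enumerate}
\item[(J1)] $J(u\alpha+\kappa\beta,\beta)=J(\alpha,\beta)+c(u,\beta)$;
\item[(J2)] $J(\alpha,\beta)-J(\beta,\alpha)=c(\alpha,\beta)$;
\item[(J3)] $J(\alpha,\beta)=0$ if $\beta\in R^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(v,w)$ be a basis of $R^2$, let $\rho(x,y)=xv+yw$, and let $\phi'=\phi\circ\rho$. For neighbours $y_1,y_2$ on a path,
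\[
\omega_\phi(\rho y_1,\rho y_2)=\omega_{\phi'}(y_1,y_2)+c([v,w],\phi'y_1)-c([v,w],\phi'y_2).
\]
Summing along a path from the kernel of $\phi'$ to $(0,1)$ gives
\[
J(\phi v,\phi w)=H_\phi(w)+c([v,w],\phi w).
\]
For $v=(u,\kappa)$ and $w=(0,1)$ this is (J1). For $v=(0,1)$ and $w=(1,0)$ it gives $J(\beta,\alpha)=H_\phi((1,0))$. The step from $(1,0)$ to $(0,1)$ has weight $c(\alpha,\beta)$, so (J2) follows. If $\beta$ is a unit, then $z,(0,1)$ is a path of weight $-c(\beta,\beta)=0$, which gives (J3).
\end{proof}

\subsection{Multiplicativity}\label{s:mult}

\begin{lemma}\label{l:mult}
$V^1$ proves that $J(\alpha\alpha',\beta)=J(\alpha,\beta)+J(\alpha',\beta)$ whenever $\alpha,\alpha'\in R$ are coprime to $\beta\in R$.
\end{lemma}

\begin{proof}
Divisibility and coprimality refer to $R$. Let $\Delta(\alpha,\alpha';\beta)$ be the left side minus the right side. By (J3) it vanishes if $\beta$ is a unit, and this covers the case $\alpha\alpha'=0$. For $\alpha\alpha'\ne0$, (J2) gives
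\[
\Delta(\alpha,\alpha';\beta)=J(\beta,\alpha\alpha')-J(\beta,\alpha)-J(\beta,\alpha').
\]
So $\Delta$ also vanishes for $\beta=0$, since $\alpha,\alpha'$ are then units. By (J1) and the two expressions for $\Delta$, it is unchanged by each of the substitutions
\begin{equation}\label{e:moves}
\alpha\mapsto u\alpha+\kappa\beta,\qquad\alpha'\mapsto u\alpha'+\kappa\beta,\qquad\beta\mapsto u\beta+\kappa\alpha\alpha',
\end{equation}
where $u\in R^*$ and $\kappa\in R$.

Suppose that there is a counterexample. By \eqref{e:moves} there is one with $\alpha,\alpha',\beta\in\OO$ and $\|\alpha\|,\|\alpha'\|\le\|\beta\|$. By $\Sigma^{1,b}_1$-minimization, take such a counterexample with the least binary length of $\|\beta\|$. Call a nonzero $x\in R$ \emph{small} if it has an associate in $\OO$ of size at most $\|\beta\|/2$. We have three facts.
\begin{enumerate}
\item[(a)] If $x$ is small, then $J(\cdot,x)$ is multiplicative. This follows from \eqref{e:moves} and minimality.
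\item[(b)] A divisor of a small element is small. To see this, clear its denominator and compute its greatest common divisor with the associate from the definition.
\item[(c)] If $xy$ is small and coprime to $\beta$, then $\Delta(x,y;\beta)=0$. Indeed, by \eqref{e:moves} we may replace $\beta$ by its $2$-remainder modulo the associate of $xy$, and this remainder is zero or small.
\end{enumerate}

Replace $\alpha,\alpha'$ by their $4\ell$-remainders $\eta\beta,\eta'\beta$. Then write
\[
e\alpha\alpha'=\kappa\beta+\gamma,
\]
where $\gamma=\eta''\beta$ is a $4$-remainder and $\|e\|\le4\ell^2$. The elements $\alpha,\alpha',\gamma$ are coprime to the nonunit $\beta$, so they are nonzero and small. If $\kappa=0$, then $\alpha\alpha'$ is small, contrary to (c). Otherwise $\kappa$ is small too, because
\[
\|\kappa\|=\|e\eta\eta'\beta-\eta''\|\le\frac{4\ell^2}{16\ell^2}\|\beta\|+\frac14\le\frac{\|\beta\|}{2}.
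\]

Let $\delta=\gcd(\alpha,\gamma)$ and $\delta'=\gcd(\alpha',\gamma/\delta)$. The product $\delta\delta'$ divides $\kappa\beta$ and is coprime to $\beta$, so it divides $\kappa$. Put
\[
a=\frac\alpha\delta,\qquad a'=\frac{\alpha'}{\delta'},\qquad y=\frac{\kappa}{e\delta\delta'},\qquad h=\frac{\gamma}{e\delta\delta'} .
\]
These four elements are small by (b), and $aa'=y\beta+h$. Both $a$ and $a'$ are coprime to $h$, so $aa'$, $y\beta$ and $h$ are pairwise coprime. By (J1) we have $J(\alpha\alpha',\beta)=J(\delta\delta'h,\beta)$. Applying (c) to the products $\delta\delta'h$, $\delta a$ and $\delta'a'$, we get
\[
\Delta(\alpha,\alpha';\beta)=J(h,\beta)-J(a,\beta)-J(a',\beta).
\]

Since $c$ is a symbol and signs do not affect it, $\partial c(aa',y\beta,h)=0$. Expand this value, rewrite each term by (J2), and collect the terms by the second argument of $J$. The result is
\begin{align*}
0={}&\bigl(J(h,a)-J(y,a)-J(\beta,a)\bigr)+\bigl(J(h,a')-J(y,a')-J(\beta,a')\bigr)\\
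&+\bigl(J(y,h)+J(\beta,h)-J(a,h)-J(a',h)\bigr)\\
&+\bigl(J(a,y)+J(a',y)-J(h,y)\bigr)+\bigl(J(a,\beta)+J(a',\beta)-J(h,\beta)\bigr).
\end{align*}
The first four brackets vanish by (a), (J1) and the equation $aa'=y\beta+h$. The last one is $-\Delta(\alpha,\alpha';\beta)$. So $\Delta(\alpha,\alpha';\beta)=0$, a contradiction.
\end{proof}

\subsection{Soundness of the certificates}

\begin{theorem}\label{t:residue}
$V^1$ proves that if $(n,\psi)$ has a residue certificate, then $\psi(d)=0$ for every positive divisor $d$ of $n$.
\end{theorem}

\begin{proof}
By (C2), $\alpha_0$ is a unit of $R$ and $\alpha_0\equiv\xi_0^\ell$ modulo $dR$. In particular $\xi_0$ is coprime to $d$. Lemmas \ref{l:J} and \ref{l:mult} give
\[
c(\alpha_0,d)=J(\alpha_0,d)-J(d,\alpha_0)=J(\xi_0^\ell,d)=\ell\,J(\xi_0,d)=0 .
\]
By (C3), $d$ is coprime to $\ell f$ and $v(d)=0$ in every tame table. So $c(\alpha_0,d)$ equals the right side of (C4) for $a=d\bmod\ell^2f$, and this is $\psi(d)$.
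\end{proof}

\begin{theorem}\label{t:sound}
$V^1$ proves that if $\mathrm{Cert}(n,W)$ holds, then $n$ has no divisor $d$ with $1<d<n$.
\end{theorem}

\begin{proof}
This is clear for a trivial certificate. Let $W$ be nontrivial and let $d$ be such a divisor. By (P1), $d$ is coprime to $s$. Choose $i<t$ with $i\equiv\chi_{\ell,q_\ell}(d)\pmod\ell$ for all primes $\ell\mid t$ with $Q_\ell\ne\emptyset$. By (P2) and Theorem \ref{t:residue}, we have $\chi_{\ell,q}(d)=i\,b_{\ell,q}$ for all $q\in Q_\ell$. Thus $d\bmod q$ lies in $L_{i,q}$ for every $q\in Q$.

By (P3), $s$ divides $F_i(d)$ and $|F_i(d)|<s$. So $F_i(d)=0$, and $G(d)=0$ by (P4). Let $a=d\bmod r$. We can write $G(d)-G(\hat a)=(d-\hat a)U$ with an integer $U\equiv G'(a)\not\equiv0\pmod r$. Hence $r^m$ divides $d-\hat a$. Both numbers lie in $[0,r^m)$, so $d=\hat a$, which (P4) forbids.
\end{proof}

\subsection{The main result}\label{s:main}

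\begin{theorem}[The main result]\label{t:main}
For every $m$-bit prime $p$, the tautology $\tau_p$ has an Extended Frege proof of size $m^{O((\log\log m)^2)}$.
\end{theorem}

\begin{proof}
Consider the following statement: if $Z$ is an accepting computation of the verifier for $\mathrm{Cert}(n,W)$, and $Y$ is a computation of the multiplication circuit on $x,y$ with output $n$, then $x=1$ or $y=1$. It is a $\Sigma^{1,b}_0$-formula, and $V^1$ proves it by Theorem \ref{t:sound}. By Theorem \ref{t:cook}, its translations have polynomial size EF-proofs.

Let $W$ be the certificate for $p$ from Theorem \ref{t:complete}, and let $Z$ be the computation of the verifier on $(p,W)$. Substitute the bits of $p$, $W$ and $Z$ into the proof for the corresponding lengths. The first hypothesis becomes a true formula without atoms, which has a polynomial size proof by evaluation. Removing it by modus ponens yields $\tau_p$. The whole proof has size polynomial in $m+|W|=m^{O((\log\log m)^2)}$.
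\end{proof}

The argument of Kraj\'{\i}\v{c}ek and Pudl\'ak \cite{KP} can now be run without additional axioms. Recall that EF has \emph{feasible interpolation} if every EF-proof of $\neg U(\bar x,\bar y)\vee\neg V(\bar x,\bar z)$ yields a circuit, of size polynomial in the size of the proof, that separates the sets defined by $\exists\bar y\,U$ and $\exists\bar z\,V$.

\begin{corollary}
If EF has feasible interpolation, then factoring arbitrary $m$-bit integers and computing discrete logarithms modulo arbitrary $m$-bit primes both have circuits of size $m^{O((\log\log m)^2)}$.
\end{corollary}

\begin{proof}
Call a factorization \emph{certified} if each factor comes with a primality certificate. By Theorem \ref{t:sound} and B\'ezout's identity, $V^1$ proves that any two certified factorizations of a number have the same least factor.

For the discrete logarithm of $y$ to a primitive root $g$ modulo $p$, a witness is a certified factorization of $p-1$ together with $x<p-1$. We require $g^x\equiv y$, $g^{p-1}\equiv1$, and $g^{(p-1)/r}\not\equiv1$ for each factor $r$. The theory $V^1$ proves that $x$ is unique. Indeed, two values $x\ne x'$ give $g^\delta\equiv1$ for $\delta=\gcd(x-x',p-1)$, and this proper divisor of $p-1$ divides some $(p-1)/r$.

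In both cases, translate the statement that two witnesses cannot disagree on the $j$-th bit of the answer, allowing certificates of the length given by Theorem \ref{t:complete}. Interpolation gives a circuit for that bit. A full factorization is obtained by extracting the least prime factor at most $m$ times.
\end{proof}

\section{Conclusion notes}

We gave a nondeterministic primality test whose soundness is provable in $V^1$ and whose certificates have length $m^{O((\log\log m)^2)}$. The same bound therefore holds for EF-proofs of $\tau_p$, and so for Extended Resolution. The theory uses neither Fermat's little theorem nor counting in exponentially large sets. Completeness of the test is proved outside the theory, so the witnessing theorem does not turn our proof into a factoring algorithm.

The bound exceeds a polynomial for two reasons. The number $t$ must have more than $m$ divisors, and the test treats each $i<t$ separately. This costs $m^{O(\log\log m)}$, as in the test of \cite{APR}. The tables for a prime $\ell\mid t$ have size $\ell^{O(\ell)}$, where $\ell$ is as large as $\log m\log\log m$ up to a constant. This gives the second factor $\log\log m$ in the exponent. It remains open whether both costs can be avoided, that is, whether the tautologies $\tau_p$ have EF-proofs of polynomial size.

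\end{document}
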